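# The Computational Complexity of Arnold's Conjecture on the Torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conley and Zehnder proved Arnold's conjecture for the torus. In particular, every Hamiltonian diffeomorphism of $\mathbb T^{2n}$ has a fixed point. Many existence theorems, such as those of Brouwer and Borsuk–Ulam, have been matched with a class of total search problems. We do the same for this one. For every $n\ge2$, finding an approximate fixed point is complete for FREGE, the class of search problems whose totality can be established by reasoning about polynomial space. The problem is therefore hard for PPA, PPP and PLS at once. Hardness holds already on $\mathbb T^4$, for smooth maps composed of a fixed number of symplectic Euler steps.

**Keywords.** Arnold Conjecture, Hamiltonian Diffeomorphism, Total Search Problem, Frege Proofs.

## 1 Introduction

A mechanical system with periodic forcing is described by its time-one map, and the fixed points of this map are periodic motions. On a torus, topology alone does not provide a fixed point, since a translation has none. Arnold conjectured that the Hamiltonian structure does, and Conley and Zehnder [8] proved it. Their fixed point is a critical point of an action functional that is unbounded above and below. Descent need not find it, and degree theory does not detect it. This paper determines how hard it is to compute.

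### 1.1 Problem statement

Write points of $\mathbb R^{2n}$ as $z=(x,y)$. Let $S$ be a $\mathbb Z^{2n}$-periodic function whose gradient is $\frac12$-Lipschitz. The *step* $\Phi_S:(x,y)\mapsto(X,Y)$ is defined by
$$X=x+\partial_yS(x,Y),\qquad Y=y-\partial_xS(x,Y).$$
Every Hamiltonian diffeomorphism of $\mathbb T^{2n}$ lifts to a composition $\varphi=\Phi_{S_{k-1}}\circ\dots\circ\Phi_{S_0}$. The theorem of Conley and Zehnder gives a fixed point of $\varphi$ in $\mathbb R^{2n}$.

Fix $n\ge1$ and $k\ge2$. An instance of $\mathrm{Arnold}_{n,k}$ specifies $\varepsilon=2^{-b}$, where $b$ is written in unary and exceeds a constant depending on $n$ and $k$. Put $\delta=\varepsilon^3$. For each $j\in\mathbb Z/k$ the instance contains a Boolean circuit on the grid $\delta\mathbb Z^{2n}/\mathbb Z^{2n}$. It returns a number $s_j(z)\in[-1,1]$ and a vector $s_j'(z)=(s_j^x,s_j^y)\in[-1,1]^{2n}$, meant to approximate $S_j$ and $\nabla S_j$. There are two kinds of solution.

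- An *approximate closed orbit* consists of points $(x_j,y_j)\in\delta\mathbb Z^{2n}$, $j\in\mathbb Z/k$, such that all coordinates of the residuals
$$x_j-x_{j+1}+s_j^y(x_j,y_{j+1}),\qquad y_{j+1}-y_j+s_j^x(x_j,y_{j+1})\tag{1}$$
have absolute value at most $\varepsilon$.
- A *violation* consists of an index $j$ and grid points with $|z-\bar z|\le1$ such that
$$|s_j'(\bar z)-s_j'(z)|>\tfrac12|\bar z-z|+\delta\quad\text{or}\quad|s_j(\bar z)-s_j(z)-\langle s_j'(z),\bar z-z\rangle|>|\bar z-z|^2+\delta .$$

Solutions may be translated by $\mathbb Z^{2n}$, so they can be written with polynomially many bits. If the circuits approximate admissible functions $S_j$ and their gradients within $\delta/3$, there are no violations. In that case the first point $z_0$ of an approximate closed orbit satisfies $|\varphi(z_0)-z_0|=O(\varepsilon)$.

The problem of this paper is *to identify the complexity class for which $\mathrm{Arnold}_{n,k}$ is complete*.

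### 1.2 Our contribution

The class FREGE is defined in Section 2.2.

**Theorem 1.1.** *There is a constant $k_0$ such that, for all fixed $n\ge2$ and $k\ge k_0$, the problem $\mathrm{Arnold}_{n,k}$ is FREGE-complete under polynomial-time many-one reductions.*

The proof also gives the following.

- Membership in FREGE holds for all $n\ge1$ and $k\ge2$.
- The hard instances describe smooth Hamiltonian diffeomorphisms and have no violations.
- The problem is hard for PPA, PPP and PLS by black-box reductions. By the separations in [3, 15], for each of these classes there is an oracle relative to which the problem lies outside it.

For a single step, the fixed points are the critical points of $S$, and gradient descent places the problem in PLS. The theorem thus measures the gap between this elementary case of Arnold's conjecture and the general one.

### 1.3 Overview

Section 2 introduces the binary icosahedral group $G$ and the class FREGE. Section 3 converts a problem in FREGE into a labeling of a large square grid by elements of $G$. The product of the labels around the grid is nontrivial, and every cell with nontrivial product reveals a solution.

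Section 4 converts this labeling into a function on $\mathbb R^3\times S^1$. Outside a compact set the function is an indefinite quadratic form, and all its critical points lie over such cells.

Section 5 constructs a Hamiltonian map of $\mathbb T^4$ whose fixed points form eight circles, with an indefinite generating function near each of them. Inserting the function of Section 4 at these circles proves hardness. Section 6 proves membership. Appendix A states the classical facts that we use.

### 1.4 Related work

The classification of existence theorems by their search problems goes back to Papadimitriou [16]. Brouwer's theorem and the hairy ball theorem are PPAD-complete [16, 7, 10]. The Borsuk–Ulam theorem is PPA-complete [1]. Finding a stationary point on a square is complete for $\mathrm{PPAD}\cap\mathrm{PLS}$ [9]. We know of no published classification of the Conley–Zehnder theorem.

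**Larger classes.** Goldberg and Papadimitriou [11] proposed using proof systems to unify the standard classes. The class considered here arises from the theory $U^1_2$ of bounded arithmetic. Its complete problems include a local improvement principle [13] and finding an error in an exponentially long Frege refutation [4]. Thapen [18] describes it by counterexample reductions to PSPACE. Our definition is his, up to notation, and our proofs use no other characterization.

**Techniques.** Section 3 builds on Barrington's simulation of Boolean gates by commutators [2] and on the conversion of query strategies into proofs due to Pudlák and Buss [17]. Hamiltonians that rotate by slightly less than a full turn are familiar from the theory of symplectic capacities [12]. Section 6 discretizes the standard linking argument for Chaperon's finite-dimensional action [6, 14].

## 2 Preliminaries

### 2.1 Mathematical background

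**The binary icosahedral group.** The unit quaternions $S^3$ act on $\mathbb R^3$ by rotations. Inscribe a regular icosahedron in the unit sphere, with algebraic coordinates and with no vertex in the plane $\Pi=\{u_3=0\}$. Let $G\subset S^3$ be the group of quaternions preserving it. This group acts transitively on the directed edges of the icosahedron. It is perfect and has trivial Schur multiplier (Appendix A).

**Efficient functions.** A smooth map is *efficient* if, on compact sets, it and its first derivatives can be evaluated to $b$ bits in time polynomial in $b$. Examples are the elementary functions with algebraic parameters, the usual cutoff functions built from $e^{-1/s}$, and their compositions.

Suppose that a smooth map on a compact domain is efficient on an open set. By the Weierstrass theorem and a cutoff, it has arbitrarily good efficient $C^2$-approximations that agree with it on a given compact subset of that open set. We apply this only to fixed maps, which do not depend on the instance.

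### 2.2 Computational model

A *table* for a search problem assigns to each instance a family of entries. Indices and entries are strings of polynomial length. Every index has a polynomially bounded *depth*, computable in polynomial time. A polynomial-time *rule* computes each entry from the instance and from entries of smaller depth.

A *claimed table* is an arbitrary assignment of strings to the indices. An *error* is an index whose claimed entry differs from the result of applying the rule to the claimed entries. A *checker* is a polynomial-time algorithm that, given oracle access to any claimed table, returns a solution of the instance or an error.

**Definition 2.1.** A search problem with solutions verifiable in polynomial time belongs to FREGE if it has a table and a checker.

The true table has no errors, so such a problem is total.

Tables can hold exponentially long sums. Let $a(u,v)\in\{0,1\}$ be computable in polynomial time from entries already defined. We adjoin the sums $M(I,J)$ of $a$ over products of dyadic intervals, taken in $\mathbb Z$ or in $\mathbb F_2$. The rule splits $I$ if $|I|>1$, and splits $J$ otherwise. Single sums are treated in the same way.

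**Lemma 2.2.** *Unless it finds an error, a checker can do the following in polynomial time.*

1. *If a linear equation or inequality between boundedly many claimed sums over the same index fails, it finds an index at which the relation fails termwise.*
2. *If it can list the nonzero terms of a sum, it confirms that the claimed sum is correct.*
3. *It confirms that the claimed values of $\sum_u\sum_va$ and $\sum_v\sum_ua$ agree.*

*Proof.* A relation that fails on an interval fails on one of its halves, unless some claimed sum is not the sum of its halves. Repeated halving gives 1. Comparing with the true partial sums gives 2. Halving also turns a claimed sum larger than its number of terms into an error, so overflow can be ignored.

If 3 fails, halving $J$ gives an interval with $M(I,J)\ne M(I,J_0)+M(I,J_1)$, where $I$ is the full range. This inequality passes to one half of $I$. When $|I|=1$ it is an error. ∎

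**Lemma 2.3.** *FREGE contains PLS, PPA and PPP.*

*Proof.* For PLS, let $f$ be the improvement map and let the potential take values in $\{0,\dots,2^m-1\}$. Tabulate $J_0(u)=f(u)$ and $J_{i+1}(u)=J_i(J_i(u))$. The assertion that $J_i$ raises the potential of $u$ by at least $2^i$ fails for $i=m$. A failure at level $i+1$ gives a failure at level $i$ or an error. A failure at level $0$ is a solution.

For PPA, we have a graph of maximum degree two and one of its leaves. Let $a$ be its incidence matrix. All column sums are even, so by Lemma 2.2 the total is even and we find a second row with odd sum.

For PPP, we have a map $f:\{0,1\}^m\to\{0,1\}^m$. Put $a(u,v)=[f(u)=v]$. Summing by rows gives $2^m$, so we find $v$ with $\sum_ua(u,v)>[v\ne0]$. Halving this column yields a collision or a preimage of $0$. ∎

## 3 Flat labelings of a grid

Label the edges of an $L\times L$ grid by elements of $G$. A cell with bottom, right, left and top labels $a,b,c,d$ is *flat* if $ab=cd$. For $g\in G$, a *$g$-labeling* has label $g$ on one specified edge of the left side of the grid, and label $1$ on all other boundary edges.

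In this section we reduce every problem in FREGE to finding a cell that is not flat. We first show that identities between $G$-valued Boolean functions follow from identities in few variables. We then express the checker by local constraints, and build the labeling by repeated subdivision.

### 3.1 Local relations between Boolean functions

A *letter* is a set $V$ of at most four Boolean variables together with a function $\{0,1\}^V\to G$. The letter with $V=\emptyset$ and value $1$ is written $1$. A *plain tile* is a quadruple $(a,b,c,d)$ of letters that involves at most four variables in total and satisfies $ab=cd$ at every assignment.

For a finite set $Y$ of variables, let $\Gamma(Y)$ be the group generated by the letters on $Y$, with a relation $ab=cd$ for each plain tile and with the letter $1$ as identity.

**Lemma 3.1.** *The natural map $\Gamma(Y)\to G^{\{0,1\}^Y}$ is an isomorphism.*

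*Proof.* Take two functions, each constant on a subcube and equal to $1$ elsewhere. Their commutator is a function of the same kind for the intersection of the subcubes. Since $G$ is perfect, the functions of one variable therefore generate $G^{\{0,1\}^Y}$, and the map is onto.

For $|Y|\le4$ the relations identify each letter with its extension to $Y$, and they contain the multiplication table. So the lemma holds in this case. It follows that every $\Gamma(Y)$ is generated by letters with at most one variable. It is also perfect, being generated by images of perfect groups.

We continue by induction on $|Y|$. Fix $v\in Y$. For $\alpha\in\{0,1\}$, let $K_\alpha$ be generated by the letters that involve $v$ and at most one other variable, and that equal $1$ when $v\ne\alpha$. Every letter with at most one variable lies in $K_0K_1$. Generators of $K_0$ commute with generators of $K_1$, because such an identity involves at most three variables. Hence $K_0$ and $K_1$ are normal, and $K_0\cap K_1$ is central.

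Let $w$ be a word in letters with at most one variable, representing the constant function $1$. Modulo $K_{1-\alpha}$, it equals the word obtained by substituting $v=\alpha$. That word is trivial in $\Gamma(Y\setminus\{v\})$ by induction, and hence in $\Gamma(Y)$. Thus $w\in K_0\cap K_1$.

So $\Gamma(Y)$ is a perfect central extension of a power of $G$. By Appendix A its kernel is trivial. ∎

### 3.2 Forbidden patterns

Fix a problem in FREGE and an instance. We first replace its table by Boolean *nodes*, each a function of at most three nodes of smaller depth.

Let the rule read at most $r$ bits. A node consists of an index, a bit position, and a list of answers to the first reads of the rule. If the rule stops after these answers, the node is a constant. Otherwise the node uses the next bit read to select between its two extensions. Its depth is $(r+1)$ times the depth of the index, plus $r$, minus the length of the list.

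Claimed values of the nodes with empty list form a claimed table. Following the reads of the rule turns an error in that table into an error at a node. We may thus assume that the checker reads nodes, that it reads exactly $q$ distinct ones, and that it reads an erroneous node and its inputs before reporting it. Let $D$ bound the depth of all nodes.

For a string $\pi$ of fewer than $q$ answers, let $v_\pi$ be the next node read by the checker. For $|\pi|\le q$ we add a node $C_\pi$ of depth $D+1+|\pi|$, defined by
$$C_\emptyset=1,\qquad C_{\pi\alpha}=C_\pi\wedge[v_\pi=\alpha].$$
A *pattern* is an assignment to at most four nodes. The following patterns are *forbidden*.

| Type | Pattern | Rank |
|---|---|---|
| 1 | values of a node and its inputs that form an error | depth of the node |
| 2 | $C_\pi=1$ and $v_{\pi'}=1-\alpha$, where $\pi'\alpha$ is a prefix of $\pi$ | depth of $C_\pi$ |
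| 3 | $C_\pi=1$ | $D+2q+2-\lvert\pi\rvert$ |
| 4 | the empty pattern | $H=D+2q+3$ |

The rank of a pattern is at least the depth of each of its nodes. A pattern of type 3 is *solving* if $|\pi|=q$ and the answers $\pi$ make the checker return a solution.

*Level $\ell$* consists of the nodes of depth at most $\ell$ and the forbidden patterns of rank at most $\ell$. An assignment at level $\ell-1$ extends to level $\ell$ by evaluating the nodes of depth $\ell$.

**Lemma 3.2.** *Let $\ell\ge1$. For a forbidden pattern of level $\ell$ that is not solving, one can compute a list of $O(1)$ forbidden patterns of level $\ell-1$ with the following property. Every assignment at level $\ell-1$ whose extension matches the given pattern matches a pattern in the list.*

*Proof.* If the rank is less than $\ell$, take the pattern itself. Suppose that the rank is $\ell$.

For type 1 the list is empty. For type 2 it is empty if $\pi=\pi'\alpha$. Otherwise it consists of the same pattern with the last bit of $\pi$ removed.

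For type 3 with $|\pi|<q$, take the patterns of types 1 and 3 for $C_{\pi0}$ and $C_{\pi1}$. If $|\pi|=q$, the answers $\pi$ exhibit an error. Take this pattern of type 1, together with the patterns of type 2 that tie $C_\pi$ to the at most four answers involved.

For type 4, take the patterns of types 1 and 3 for $C_\emptyset$. ∎

### 3.3 Construction of the labeling

Letters of level $\ell$ use the nodes of that level as variables. A *pattern letter* is a letter on the nodes of a forbidden pattern that equals $1$ at every assignment other than this pattern. Besides plain tiles we allow two further kinds.

- A *pattern tile* has a pattern letter on one side and $1$ on the other three. It records the pattern.
- A *marked tile* has arbitrary letters on its sides. It records a solution of the instance.

A letter of level $\ell$ becomes a function of at most twelve nodes of level $\ell-1$. By a fixed rule we write this function as a product of exactly $B$ letters of level $\ell-1$, where $B$ is an absolute constant. A letter without variables is written as itself followed by $1$'s.

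For an integer $\mu$, put $M=(B+1)\mu$. The *expansion* of the letter is the sequence of $M$ letters that has these factors at positions $\mu,2\mu,\dots,B\mu$, and $1$ elsewhere.

**Lemma 3.3.** *There is an absolute constant $\mu$ with the following property. Given a tile of level $\ell\ge1$, one can compute an $M\times M$ array of tiles of level $\ell-1$ that agree on common edges, and whose four outer sides are the expansions of the sides of the given tile.*

*Proof.* If the tile is marked or records a solving pattern, label the inner edges by $1$ and mark all cells with the solution.

Otherwise let $\mathbf a,\mathbf b,\mathbf c,\mathbf d$ be the four words of length $B$. Take the list of Lemma 3.2, or the empty list for a plain tile. Let $Y$ be the bounded set of nodes occurring in these words and patterns. The functions $\mathbf c^{-1}\mathbf a\mathbf b$ and $\mathbf d$ agree at all assignments that match no pattern in the list.

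Since $G$ is perfect, the pattern letters of the list normally generate all functions supported on the remaining assignments. By Lemma 3.1, $\mathbf c^{-1}\mathbf a\mathbf b$ can therefore be rewritten into $\mathbf d$ by the following moves: replace $ab$ by $cd$ for a plain tile, or insert or delete $1$ or a pattern letter. Formal inverses are not needed, because every letter has an inverse letter. Up to renaming nodes there are finitely many cases, so the number of moves is bounded by a constant independent of $\mu$.

We fill the array row by row, starting from the bottom. A single row can carry out any one of the following operations, while copying all other letters upward.

- It can slide a letter $a$ across a run of $1$'s of any length. The vertical edges on the way carry $a^{-1}$ for a slide to the right, and $a$ for a slide to the left.
- It can replace adjacent letters $a,b$ by $c,d$. The edge between the two cells carries $a^{-1}c$.
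- It can insert or delete a pattern letter, using a pattern tile.
- If the first and last positions hold $1$, it can absorb labels $c$ and $b$ from the left and right sides. This puts $c^{-1}$ in the first position and $b$ in the last.

We use the last operation in rows $\mu,2\mu,\dots,B\mu$, and clear the end positions by slides in between. After row $B\mu$ the word is $\mathbf c^{-1}\mathbf a\mathbf b$. Rewriting it into $\mathbf d$ and sliding the letters into place takes a number of rows that is bounded independently of $\mu$. For large $\mu$ there is enough room. ∎

**Corollary 3.4.** *Fix $g\in G$ and a problem in FREGE. For each instance there is a $g$-labeling of a grid of size $L=2^{\mathrm{poly}}$ whose labels are computable in polynomial time. From any cell that is not flat, a solution is computable in polynomial time.*

*Proof.* At level $H$ the empty pattern is forbidden. Hence the tile with the constant $g$ on its left side and $1$ elsewhere is a pattern tile. Apply Lemma 3.3 through all $H$ levels. Neighboring arrays fit together, because an expansion depends only on the letter and the level. This gives a grid of size $L=M^H$, and any one of its tiles is computed in $H$ steps.

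The nodes of level $0$ are constants, and we evaluate all letters at their true values. These values match no forbidden pattern of rank $0$, so every unmarked tile becomes flat. The boundary has a single label $g$, at a known position on the left side. ∎

## 4 Hiding a circle of critical points

Write $u=(u',u_3)\in\mathbb R^2\times\mathbb R$, and let $Q(u)=|u'|^2-u_3^2$. As a function on $\mathbb R^3\times S^1$, the form $Q$ has a circle of critical points. We modify it so that all critical points lie over cells that are not flat.

The modified function is $f_t(u)+t$, where $f_1=f_0-1$. It has no critical points as long as $\partial_tf_t\ge0$ at every critical point of $f_t$. This cannot hold everywhere, since the height of the pass between the two valleys of $f_t$ must drop by $1$. The labeling lets us confine the failure to the cells that are not flat.

### 4.1 Opening a pass by a rotation

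Some edge of the icosahedron joins a vertex $e_-$ below $\Pi$ to a vertex $e_+$ above it. Some edge also lies entirely above $\Pi$, because the five neighbors of a vertex sum to a positive multiple of that vertex. Fix $g\in G$ such that $g[e_-,e_+]$ lies above $\Pi$.

Let $\chi(\omega)=\lambda\prod_e|\omega-e|^2-1$ for $\omega\in S^2$, where the product runs over the vertices. This function is $G$-invariant and negative at the vertices. Choose the integer $\lambda$ so large that $\chi>1$ on $\Pi\cap S^2$.

**Lemma 4.1.** *There are an efficient function $P$ on $\mathbb R^3$, an efficient compactly supported map $\psi:\mathbb R\to\mathbb R^2$ and an integer $K$ with the following properties. We have $P(u)=\chi(u/|u|)$ near the shell $1\le|u|\le2$, and $P=Q$ outside a compact set. Put $P^g(u)=P(gu)$ for $|u|\le1$, and $P^g=P$ elsewhere. Then*
$$P^g\le Q_+:=K|u'-\psi(u_3)|^2-u_3^2/K,\qquad Q_-:=|u'|^2/K-Ku_3^2\le P-1 .$$

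*Proof.* Extend the segment $[e_-,e_+]$ radially across the shell at both ends. Continue it to a polygonal curve along which $u_3$ increases strictly, and which coincides with the $u_3$-axis far from the origin. Let $E$ be the union of $g[e_-,e_+]$ and the part of this curve outside the unit ball. Then $E$ is closed and disjoint from $\Pi$.

We require $P>1$ on $\Pi$ and $P<0$ on $E$. The function $\chi(u/|u|)$ satisfies these conditions near the shell, and $Q$ satisfies them far away. On any ball some polynomial with rational coefficients satisfies them. A partition of unity gives $P$.

The function $P^g$ is smooth because $\chi$ is invariant, and it is negative along the whole curve. After a small perturbation, the curve is the graph $u'=\psi(u_3)$ of an efficient map.

Outside a large fixed ball both inequalities hold for all $K\ge4$. Inside the ball, $P^g$ is bounded above by a negative constant near the graph, while $Q_+\ge-O(1/K)$. Away from the graph, $Q_+\to\infty$ uniformly as $K\to\infty$. This proves the first inequality for large $K$. The second follows in the same way, with $\Pi$ in place of the graph. ∎

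### 4.2 Construction of the function

For each $a\in G$ fix an efficient path $\gamma_a:[0,1]\to S^3$ from $1$ to $a$, constant near its ends. Take $\gamma_1\equiv1$.

For each quadruple $(a,b,c,d)$ of labels we fix an efficient function of $(\omega,s,t)\in S^2\times[0,1]^2$. Near the bottom, right, left and top sides it equals, respectively,
$$\chi(\gamma_a(s)\omega),\qquad\chi(\gamma_b(t)\omega),\qquad\chi(\gamma_c(t)\omega),\qquad\chi(\gamma_d(s)\omega).\tag{2}$$
Near the corners all these expressions equal $\chi(\omega)$.

If $ab=cd$, the paths $\gamma_a$, $a\gamma_b$, $\gamma_c$ and $c\gamma_d$ fit together to a map from a collar of the square to $S^3$. Since $S^3$ is simply connected, this map extends to an efficient map $\gamma(s,t)$ on the square. We then choose the function $\chi(\gamma(s,t)\omega)$, which satisfies (2) by invariance. If $ab\ne cd$, we extend (2) by a cutoff.

**Lemma 4.2.** *Given a $g$-labeling of size $L$ with labels computable in polynomial time, there is a smooth function $F$ on $\mathbb R^3\times(\mathbb R/\mathbb Z)$ with the following properties.*

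1. *$F(u,t)=Q(u)$ for $|u|\ge1$.*
2. *$F$ and $\nabla F$ can be evaluated in polynomial time, and the second derivatives of $F$ are $O(L^2)$.*
3. *$|\nabla F|=\Omega(1/L)$, except at points lying over a cell that is not flat. Here the cell is determined by $(|u|,t)$ through a fixed affine change of coordinates.*

*Proof.* We define $f_t$ for $0\le t\le1$ in four stages of equal duration. Each stage is parametrized so that $f_t$ is independent of $t$ near its ends.

*Stage 1: from $P$ to $P^g$.* Identify the grid with the rectangle that has horizontal coordinate $|u|\in[1,2]$ and vertical coordinate $t$. Over each cell, insert the function chosen for its labels, with $\omega=u/|u|$. For $|u|\ge2$ put $f_t=P$. For $|u|\le1$ put $f_t(u)=P(\gamma(t)u)$. Here $\gamma(t)$ equals $1$ below the edge labeled $g$, follows $\gamma_g$ along that edge, and equals $g$ above it. By (2) the pieces fit together smoothly.

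*Stage 2: from $P^g$ to $Q_+$,* by linear interpolation.

*Stage 3: from $Q_+$ to $Q_-$,* through the functions $a|u'-\theta\psi(u_3)|^2-bu_3^2$. The triple $(a,b,\theta)$ moves along the segment from $(K,1/K,1)$ to $(1/K,K,0)$.

*Stage 4: from $Q_-$ to $P-1$,* by linear interpolation.

On any fixed ball, and away from the cells that are not flat, we claim that
$$\partial_tf_t\ge-O(L)\,|\nabla_uf_t|.\tag{3}$$
In Stage 1, the restriction of $f_t$ to each sphere around the origin evolves by rotations of speed $O(L)$, which gives (3). In Stages 2 and 4 we have $\partial_tf_t\ge0$ by Lemma 4.1. In Stage 3, the quantity $|u'-\theta\psi(u_3)|+|u_3|$ is $O(|\nabla_uf_t|)$, and $|\partial_tf_t|$ is at most a constant times this quantity.

Since $f_1=f_0-1$, the function $f_t+t$ is smooth and periodic in $t$. Wherever (3) holds, its gradient has norm $\Omega(1/L)$.

Outside a fixed ball, all stages satisfy $|f_t|=O(|u|^2)$ and $\langle\nabla_uf_t,\nabla Q\rangle=\Omega(|u|^2)$. Let $\beta$ be a cutoff function of $\log|u|$ that rises from $0$ to $1$ outside this ball. If it rises slowly enough, then $|u|\,|\nabla\beta|$ is small, and the second estimate persists for $(1-\beta)(f_t+t)+\beta Q$.

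This function equals $Q$ outside a ball of constant integer radius $R$. We replace $u$ by $Ru$ and divide by $R^2$ to obtain $F$. ∎

## 5 Hamiltonian maps with hidden fixed points

Lemma 4.2 applies only where the generating function is indefinite. A single step cannot have this property at all its fixed points, since its generating function has a minimum and a maximum. We deal with these extrema by making the map rotate through almost a full turn around them. It then looks like a small rotation in the opposite direction.

### 5.1 A map with eight circles of fixed points

Let $n=2$, and consider the eight circles in $\mathbb T^4$ on which $x_1,y_1,y_2\in\{0,\frac12\}$. They are parametrized by $x_2$. We call the offsets of $x_1,y_1,y_2$ from such a circle its *transversal coordinates*.

**Lemma 5.1.** *For every sufficiently small rational $\eta>0$ there are $k$ and efficient periodic functions $S_0,\dots,S_{k-1}$, of $C^2$-norm at most $\frac14$, with the following properties.*

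1. *The fixed points of $\varphi$ in $\mathbb R^4$ are exactly the lifts of the eight circles.*
2. *Near each circle, $\Phi_{S_{k-2}}\circ\dots\circ\Phi_{S_0}$ is the identity.*
3. *Near each circle, $S_{k-1}$ is a constant plus a quadratic form in the transversal coordinates. Its Hessian is $\eta\operatorname{diag}(\pm1,\pm1,\pm1)+O(\eta^2)$, and both signs occur.*

*Proof.* Choose a smooth $1$-periodic function $c$ with $|c''|\le1$ and with critical points only at $0$ and $\frac12$. Let $c(s)=s^2/2$ near $0$, and $c(s)=c(\frac12)-(s-\frac12)^2/2$ near $\frac12$. Put $h=c(x_1)+c(y_1)$, and let $[0,m]$ be its range.

Let $\beta$ be a periodic bump function that equals $1$ near $0$, is supported in $(-\frac14,\frac14)$, and is nonincreasing in $|s|$ there. Let $\theta$ be smooth, with $0\le\theta'\le1$, with $\theta'=1$ near $0$, and with $\theta=0$ on $[m/4,m]$. Thus $\theta\le0$. Define
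$$W=\beta(y_2)\,\theta(h)-\beta(y_2-\tfrac12)\,\theta(m-h).$$
The two terms have disjoint supports. Hence $0\le\partial_hW\le1$ and $c'(y_2)\,\partial_{y_2}W\ge0$. Now put
$$H_0=2\pi W,\qquad H_1=h+c(y_2)-2W,\qquad H=H_0+\eta H_1 .$$
Then $\eta\le\partial_hH\le2\pi-\eta$, and $\partial_{y_2}H$ vanishes exactly where $c'(y_2)$ does.

The flow of $H$ preserves $h$ and $y_2$. In unit time, $(x_1,y_1)$ follows the flow of $h$ for a time $\partial_hH\in(0,2\pi)$, and $x_2$ advances by $\partial_{y_2}H$. The vector field of $h$ is $1$-Lipschitz, so its nonconstant closed orbits have period at least $2\pi$ (Appendix A). The fixed points of the time-one map $\varphi$ are therefore the lifts of the eight circles.

The flows of $H_0$ and $H_1$ commute, because both are functions of $h$ and $y_2$. Split the time-one map of $H_0$ into $k-1$ equal steps, with $k$ large. Let the last step be the time-$\eta$ map of $H_1$. The composition is $\varphi$.

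Near the circles $(0,0,0)$ and $(\frac12,\frac12,\frac12)$, the function $W$ is $h$ plus a constant. There the flow of $H_0$ makes exactly one full turn, and $H_1=-h+c(y_2)$ up to a constant. Near the other six circles, $W=0$ and $H_1=h+c(y_2)$. In all eight cases the Hessian of $H_1$ is indefinite. The steps are linear in local coordinates, so their generating functions are quadratic there. This proves 2 and 3.

The coefficients of these quadratic forms are elementary functions of $\eta$ and $2\pi/(k-1)$, so they are computable in polynomial time. Round the additive constants to rationals, and approximate each $S_j$ by an efficient function away from the circles. In a thin tube around each circle the maps do not change. Outside these tubes $|\varphi(z)-z|$ is bounded below, so a close approximation creates no new fixed points. ∎

### 5.2 The reduction

Fix an efficient nondecreasing function $\nu$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Fix a small $\eta$, the functions of Lemma 5.1, and tubes around the circles in which statements 2 and 3 hold with room to spare. Let $k_0=k$.

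In each tube choose linear transversal coordinates $u$ in which the quadratic form is $\pm\kappa Q(u)$, with $\kappa>0$. Scale them so that the region $|u|\le3$ lies well inside the tube. Given an instance of a problem in FREGE, we proceed as follows.

**Step 1.** Construct the $g$-labeling of Corollary 3.4, for the element $g$ of Section 4.1.

**Step 2.** Construct the function $F$ of Lemma 4.2.

**Step 3.** Let $\vartheta$ be a sufficiently small rational constant times $L^{-2}$. In each tube, replace $Q(u)$ in the expression for $S_{k-1}$ by
$$\widetilde Q(u,x_2)=(1-\vartheta)\,\nu(|u|)\,Q(u)+\vartheta F(u,x_2).$$

**Step 4.** Let $\varepsilon$ be the largest power of two below a sufficiently small constant times $L^{-3}$. Output circuits that approximate the functions $S_j$ and their gradients within $\delta/3$.

### 5.3 Correctness

We have $\widetilde Q=Q$ for $|u|\ge2$, so the new $S_{k-1}$ is smooth. By statement 3 of Lemma 5.1, the change to the coordinates $u$ can be chosen with bounded condition number. In the original coordinates the Hessian of $\kappa\nu Q$ is therefore $O(\eta)$, whatever the scaling. The Hessian of $\kappa\vartheta F$ is small by the choice of $\vartheta$. Thus all gradients are $\frac12$-Lipschitz, and the instance has no violations.

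An approximate closed orbit gives a point $z$ with $|\varphi(z)-z|=O(\varepsilon)$. The first $k-1$ steps compose to a bijection that is the identity on the tubes, so it preserves their complement. Hence Step 3 does not change $\varphi$ outside the tubes. There its displacement is bounded below, so $z$ lies in a tube.

In a tube, $\varphi=\Phi_{S_{k-1}}$. The displacement of $z=(x,y)$ has length $|\nabla S_{k-1}(x,Y)|$. So $|\nabla\widetilde Q|=O(\varepsilon)$ at a point within $O(\varepsilon)$ of $z$.

For $|u|\ge1$ we have $\widetilde Q=\mu(|u|)Q$, where $\mu=\vartheta+(1-\vartheta)\nu$. Hence
$$\langle\nabla_u\widetilde Q,\nabla Q\rangle=4\mu|u|^2+2\mu'Q^2/|u|\ge4\vartheta|u|^2 .$$
The point must therefore satisfy $|u|<1$, where $\widetilde Q=\vartheta F$. By Lemma 4.2 and the choice of $\varepsilon$, it lies over a cell that is not flat. We inspect the boundedly many cells near $z$, and Corollary 3.4 returns a solution.

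For $n>2$ we let the functions ignore the additional coordinates. For $k>k_0$ we add steps with $S=0$. This proves the hardness part of Theorem 1.1.

## 6 A checker for fixed points

In this section $n$ and $k$ are fixed, and constants may depend on them. We push a disc down the gradient of the action, while its intersection number with a linear subspace stays odd. There are exponentially many descent steps, so we combine them by repeated squaring.

### 6.1 One step of descent

For $p=(x_j,y_j)_{j\in\mathbb Z/k}\in\delta\mathbb Z^{2nk}$, the *action* is
$$A(p)=\sum_j\bigl(\langle y_{j+1},x_j-x_{j+1}\rangle+s_j(x_j,y_{j+1})\bigr).$$
Its formal gradient $R(p)$ is the vector of residuals (1).

Put $N=n(k-1)$, and let $\xi=(x_j-x_{j+1})_{0\le j\le k-2}$ and $\zeta=(y_{j+1}-y_0)_{0\le j\le k-2}$. The quadratic part of $A$ is $\langle\xi,\zeta\rangle$. With $w=(\xi-\zeta)/2\in\mathbb R^N$, we get
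$$A\ge-k-|w|^2.\tag{4}$$

A *simplex* is an ordered tuple of grid points, and chains have coefficients in $\mathbb F_2$. A simplex is *small* if its diameter is at most $\varepsilon^2$. Its *height* is the largest value of $A$ at a vertex.

Let $V(p)$ be $R(p)$ with every coordinate clipped to $[-1,1]$. For a small constant $\tau$, let $D(p)$ be $p-\tau V(p)$ rounded to the grid. Let $\mathrm{Sd}$ be barycentric subdivision with rounded barycenters. Choose $r$ with $(N/(N+1))^r\le\frac14$, and put $T=\mathrm{Sd}^r\circ D$.

Define $E\Delta$ recursively as the cone from the first vertex of $\Delta$ over the cycle $T\Delta+\Delta+E\partial\Delta$. The usual formal computation gives
$$\partial T=T\partial,\qquad\partial E+E\partial=T+1 .\tag{5}$$
If $\Delta$ is small, all vertices of $T\Delta$ and $E\Delta$ lie within distance $1$ of its first vertex.

**Lemma 6.1.** *Let $\Delta$ be a small simplex of dimension at most $N$, and put $\gamma=\tau\varepsilon^2/2$. Either all simplices of $T\Delta$ are small and lower than $\Delta$ by at least $\gamma$, or a solution can be found in polynomial time.*

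*Proof.* Let $p$ be the first vertex, and put $\varrho=|R(p)|_\infty$. If $\varrho\le\varepsilon$, then $p$ is a solution. Otherwise put $v=|V(p)|_\infty=\min(1,\varrho)\ge\varepsilon$. Then $\langle R(p),V(p)\rangle\ge v\varrho$. We may assume that none of the boundedly many pairs of points used below gives a violation.

For small $\tau$ and $\varepsilon$, the Lipschitz inequality shows that $D\Delta$ has diameter at most $2\varepsilon^2$. The simplices of $T\Delta$ then have diameter at most $\varepsilon^2/2+O(\delta)$, so they are small.

Each of their vertices has the form $\bar p=p-\tau V(p)+O(\varepsilon^2)$. The Taylor inequality gives
$$A(\bar p)-A(p)\le-\tau v\varrho+O(\varepsilon^2\varrho+\tau^2v^2+\varepsilon^3)\le-\tfrac12\tau v\varrho\le-\gamma .\qquad∎$$

For an $N$-simplex $\Delta$, let $\sigma(\Delta)=1$ if the convex hull of $w(\Delta)$ contains $(t,t^2,\dots,t^N)$ for all small $t>0$. Otherwise let $\sigma(\Delta)=0$. This can be decided in polynomial time. The facets of an $(N+1)$-simplex cover a generic point of $\mathbb R^N$ an even number of times, so $\sigma\partial=0$.

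By (4) there is a constant $C_0$ such that
$$\sigma\text{ and }\sigma E\text{ vanish on small simplices of height at most }-C_0 .\tag{6}$$

Consider the grid points with $x_0=y_0=0$ and $\zeta=-\xi$. On them $w=\xi$ and $A\le k-|\xi|^2$. Let $Z$ be the sum of the simplices of the Freudenthal triangulation of the cube $|\xi|_\infty\le C_1$, with vertices in increasing order. Here $C_1$ is an integer with $k-C_1^2\le-C_0$.

The simplices of $Z$ are small and have height at most $k$. Those of $\partial Z$ have height at most $-C_0$. Exactly one simplex of $Z$, known explicitly, has $\sigma=1$.

### 6.2 The table

Choose $I=O(b)$ with $2^I\gamma\ge k+C_0$. Let $Z$ lie in the ball of integer radius $C_2$ around the origin. We keep only grid points with $|p|_\infty\le C_2+2^I$, and clip $D$ to this box. The identities (5) remain valid, and simplices now have descriptions of polynomial length.

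Regard $T$, $E$, $\partial$, $\sigma$ and $Z$ as matrices over $\mathbb F_2$. For $0\le i\le I$, the table contains the entries of the matrices defined by
$$T_0=T,\quad T_{i+1}=T_iT_i,\qquad K_0=\sigma E,\quad K_{i+1}=K_i+K_iT_i .$$
It also contains all products appearing below, with their partial sums. Its depth is polynomial.

By Lemma 2.2, a failure of associativity or distributivity among claimed products leads to an error. If the claimed products $XY$ and $X'Y$ differ at an entry, the checker finds an entry at which $X$ and $X'$ differ. The same holds for the right factor. So the checker can trace the failure of a matrix identity backward through any derivation of bounded length.

### 6.3 Correctness and termination

Call a simplex *$(a,m)$-bounded* if it is small, has height at most $a-m\gamma$, and lies in the ball of radius $C_2+m$. Consider the following assertions about the claimed table. Here $a\in\{k,-C_0\}$ and $0\le m\le2^I-2^i$.

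- **(A$_i$)** If $\Delta$ is $(a,m)$-bounded, every simplex of $T_i\Delta$ is $(a,m+2^i)$-bounded.
- **(B$_i$)** If $\Delta$ is $(-C_0,m)$-bounded, then $K_i\Delta=0$.
- **(C$_i$)** $\partial T_i=T_i\partial$.
- **(D$_i$)** $K_i\partial=\sigma+\sigma T_i$.

Throughout, the checker stops as soon as it meets an error.

It first finds a counterexample at level $I$. By Lemma 2.2 the claimed value of $\sigma Z$ is $1$. There are three cases.

- If $\sigma T_IZ=1$, it finds a simplex $\Delta$ of $Z$ and a simplex of $T_I\Delta$ with $\sigma=1$. By (6) this contradicts (A$_I$).
- If $K_I\partial Z=1$, it finds a simplex of $\partial Z$ that contradicts (B$_I$).
- Otherwise (D$_I$) fails when applied to $Z$, and hence fails at an entry that the checker can find.

Next it turns a counterexample at level $i+1$ into one at level $i$. For (A) and (B) it finds a nonzero term of the defining sum and tests the intermediate simplex. For (C) and (D) it traces the derivations
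$$\partial T_iT_i=T_i\partial T_i=T_iT_i\partial,$$
$$K_i\partial+K_iT_i\partial=K_i\partial+K_i\partial T_i=(\sigma+\sigma T_i)+(\sigma+\sigma T_i)T_i=\sigma+\sigma T_iT_i .$$

After $I$ rounds it has a counterexample at level $0$. There all sums have boundedly many nonzero terms, which can be listed. The true matrices satisfy (B$_0$) by (6). They satisfy (C$_0$) and (D$_0$) by (5) and $\sigma\partial=0$. A counterexample to one of these assertions therefore yields an error. A counterexample to (A$_0$) yields an error or, by Lemma 6.1, a solution.

Each round takes polynomial time. Hence $\mathrm{Arnold}_{n,k}\in\mathrm{FREGE}$, and Theorem 1.1 is proved. ∎

## 7 Conclusion

On tori of dimension at least four, finding the fixed point promised by Arnold's conjecture is FREGE-complete. In the black-box model it cannot be reduced to Brouwer's theorem, to the Borsuk–Ulam theorem, to the pigeonhole principle or to local search.

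Our proof of membership keeps the dimension and the number of steps fixed. Our proof of hardness needs two dimensions for the grid and two for the sphere on which $G$ acts. It leaves open the case of $\mathbb T^2$, and the closely related Poincaré–Birkhoff theorem for the annulus.

## Appendix A: Classical results used in the proofs

**Central extensions [5].** The binary icosahedral group $G\cong SL(2,5)$ satisfies $H_1(G;\mathbb Z)=H_2(G;\mathbb Z)=0$. By the Künneth formula, so does every finite power of $G$. Every central extension of such a group is a direct product with its kernel. If the extension is perfect, the kernel is therefore trivial.

**Generating functions [14].** Let $H$ be a smooth $\mathbb Z^{2n}$-periodic function, with Hamiltonian flow $\dot x=\partial_yH$, $\dot y=-\partial_xH$. For small $\tau$, the time-$\tau$ map is $\Phi_S$ for a smooth periodic function $S$ with $\|S-\tau H\|_{C^2}=O(\tau^2)$. The flow of a time-dependent periodic Hamiltonian over a short interval is likewise a step.

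**Yorke's bound [19].** A nonconstant periodic solution of $\dot z=X(z)$ in Euclidean space, where $X$ is $\Lambda$-Lipschitz, has period at least $2\pi/\Lambda$.
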